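\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[T1]{fontenc}
\usepackage[a4paper]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{subsec}[theorem]{}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Od}{\mathcal{O}}
\newcommand{\gen}[1]{\langle #1\rangle}
\begin{document}

\title[Morita equivalences for $p$-solvable groups]{Morita equivalences between blocks of $p$-solvable groups are basic}
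\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} We prove that every Morita equivalence between blocks of finite $p$-solvable groups, over a complete discrete valuation ring of characteristic zero, is basic. After Fong reduction it is induced by an isomorphism of group graded algebras, and this classifies these blocks up to Morita equivalence.
\end{abstract}

\maketitle

\section{Introduction}

A Morita equivalence between two blocks is a relation between algebras, and it is not clear how much it remembers of the groups. L.~Puig \cite{Pu} singled out the basic Morita equivalences, given by bimodules with endopermutation source, and proved that they preserve defect groups and fusion systems. T.~Cocone\c t and A.~Marcus \cite{CM} carried this theory over to group graded algebras. In these results, being basic is a hypothesis. It is an old problem to decide when the hypothesis can be dropped, and in particular whether Morita equivalent blocks have isomorphic defect groups (see \cite{Sc} and \cite[Remark 1.7]{BKL}). One has to work in characteristic zero, because non-isomorphic $2$-groups may have isomorphic modular group algebras \cite{GMR}.

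For $p$-groups, the problem was solved by K.W.~Roggenkamp and L.L.~Scott \cite{RS} and by A.~Weiss \cite{We}. Puig \cite[Theorem 8.2]{Pu} treated nilpotent blocks, and for cyclic and Klein four defect groups we refer to \cite{BKL}. The $F^*$-theorem of Roggenkamp and Scott (see \cite{HK}, \cite{He}) deals with a group having a self-centralizing normal $p$-subgroup, but only with those automorphisms of the $p$-adic group ring which are already known to preserve the ideal defined by that subgroup. For blocks with a normal defect group, M.~Livesey and C.~Marchi \cite{LM} proved that all Morita self-equivalences have linear source if $p$ is odd, and under a restriction on the defect group if $p=2$. Recently, K.~Zhang and Y.~Zhou \cite{ZZ} showed, by a reduction to solvable groups, that a block is nilpotent if it is Morita equivalent to a $p$-group algebra over the residue field.

Here we solve the problem for all blocks of $p$-solvable groups and all primes. Let $\Od$ be a complete discrete valuation ring of characteristic zero with algebraically closed residue field $k$ of characteristic $p$. By Fong reduction, a block of a $p$-solvable group is basic Morita equivalent to a twisted group algebra $\Od_\alpha\Gamma$, where $\Gamma$ is $p$-solvable, $O_{p'}(\Gamma)=1$ and $\alpha\in H^2(\Gamma,k^\times)$. The first main result, Theorem \ref{t:reduced}, says that \emph{every Morita equivalence between two such algebras is induced by an isomorphism of group graded algebras}. The second, Theorem \ref{t:basic}, says that \emph{every Morita equivalence between blocks of $p$-solvable groups is basic}. So among these blocks the Morita class determines the defect group and the fusion system, and the pair $(\Gamma,\alpha)$ is a complete invariant. In particular, $p$-solvable groups $G$ and $G'$ with $\mathbb{Z}_pG\simeq\mathbb{Z}_pG'$ satisfy $G/O_{p'}(G)\simeq G'/O_{p'}(G')$.

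The difficulty is to recognize the normal subgroup $O_p(\Gamma)$ from the algebra. In Section 3 we use support varieties to match the elements of order $p$ of the two groups. In Section 4 we show that it is enough to recognize $O_p(\Gamma)$ over $k$. In Section 5, which follows the outline of the proof of the $F^*$-theorem, we deduce that the equivalence is then graded and basic. In Section 6 we recognize $O_p(\Gamma)$, when it is abelian, by the polynomial identities of Ext algebras. Solvability enters only in Section 7, where $p$-rational characters allow us to factor out the Frattini subgroup of $O_p(\Gamma)$.

We need hypotheses on both blocks, and we make no claim about arbitrary blocks. For whole group algebras and odd $p$ there is a one-sided statement, Corollary \ref{c:onesided}. It is the only result which depends on the classification of finite simple groups.

Section 2 fixes the notation. General references are \cite{Li} for block theory, \cite[Chapter 5]{Be} for support varieties, and \cite{CM} for graded equivalences.

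\section{Preliminaries}

\begin{subsec} Let $\pi$ be a uniformizer of $\Od$, let $K$ be its field of fractions, and let $W\subseteq\Od$ be the ring of Witt vectors of $k$. Characters take values in an algebraic closure $\bar K$ of $K$. Groups are finite, modules are finitely generated, and $kX$ means $k\otimes_\Od X$. An $(\Od G,\Od G')$-bimodule is regarded as an $\Od(G\times G')$-module by $(g,g')m=gmg'^{-1}$.
\end{subsec}

\begin{subsec} \label{s:reduced} A \emph{reduced pair} $(G,b)$ consists of a group $G$ such that $Z:=O_{p'}(G)$ is central and $R:=O_p(G)$ satisfies $C_G(R)\le RZ$, together with a block idempotent $b$ of $\Od Z$. We put $A=\Od Gb$ and $\Gamma=G/Z$, and we let $P$ be a Sylow $p$-subgroup of $G$. The algebra $A$ is $\Gamma$-graded with components of rank one, that is, it is a twisted group algebra of $\Gamma$.

For a normal $p$-subgroup $V$ of $G$, let $I(V)$ be the kernel of $A\to\Od(G/V)b$, and put $\bar A=A/I(R)$. A $p'$-element which centralizes $R/\Phi(R)$ centralizes $R$, so $C_G(R/\Phi(R))=RZ$. Therefore $(G/V,b)$ is reduced whenever $V\le\Phi(R)$.
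\end{subsec}

\begin{lemma} \label{l:reduced} Let $(G,b)$ be a reduced pair.

{\rm1)} The image of $A^R$ in $\bar A$ lies in $\Od+p\bar A$. If $p=2$, it lies in $\Od+2T+4\bar A$, where $T$ is spanned by the images of the elements $g\in G$ with $g^2\in RZ$. The algebra $A^R$ is local, so $A$ is a block algebra.

{\rm2)} If $z\in G$ has order $p$, then $\Od C_G(z)b$ is a block algebra.

{\rm3)} There is an $\bar A$-lattice $L$, defined over $W$, whose rank and determinantal order are prime to $p$.
\end{lemma}

\begin{proof} 1) The algebra $A^R$ is spanned by the sums over the $R$-conjugacy classes of the elements $gb$. The image of such a sum in $\bar A$ is $|R:C_R(g)|$ times the image of $g$. If the index is $1$, this is a scalar. If $p=2$ and the index is $2$, then $g$ centralizes a hyperplane of $R/\Phi(R)$, so $g^2\in RZ$. Since $I(R)+\pi A\subseteq J(A)$, it follows that $A^R$ is local.

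2) The block idempotents of $kC_G(z)$ are supported on $p'$-elements which centralize the normal $p$-subgroup $C_R(z)$. By Thompson's $P\times Q$-lemma these elements centralize $R$, so they lie in $Z$.

3) The lattice $A\otimes_{\Od P}\Od$ has rank $|G:PZ|$. Twist it by a suitable power of the $p$-part of its determinant.
\end{proof}

\begin{subsec} \label{s:M} From now on $(G,b)$ and $(G',b')$ are reduced pairs, primed letters refer to the second pair, and $M$ is an $(A,A')$-bimodule inducing a Morita equivalence. ``By symmetry'' will mean that $M$ is replaced by its inverse $M^*$. The character of $M$ is
\[\theta(g,g')=\sum_{\chi\in\Irr(A)}\chi(g)\chi'(g'^{-1}),\]
where $\chi\mapsto\chi'$ is a bijection from $\Irr(A)$ to $\Irr(A')$. We use it to identify functions on these two sets.

The equivalence carries the symmetrizing form $|G|^{-1}\sum\chi(1)\chi$ of $A$ to the symmetrizing form $|G|^{-1}\sum\chi(1)\chi'$ of $A'$. Two such forms differ by a central unit, so there is $v\in Z(A)^\times$ with
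\begin{equation} \label{e:degrees}
\chi'(1)/|G'|=\omega_\chi(v)\,\chi(1)/|G| \qquad\text{for all }\chi,
\end{equation}
where $\omega_\chi$ is the central character. Both algebras have characters of degree prime to $p$, so $|G|_p=|G'|_p$. The residue of $\omega_\chi(v)$ does not depend on $\chi$. Hence $M\otimes_{A'}-$ sends lattices of rank prime to $p$ to lattices of rank prime to $p$.

Ideals $I$ of $A$ and $I'$ of $A'$ \emph{correspond} if $IM=MI'$, and then $M/IM$ induces a Morita equivalence between $A/I$ and $A'/I'$. This correspondence is a bijection which respects inclusions, products, radicals and annihilators of modules. The same holds over $k$.
\end{subsec}

\begin{definition} \label{d:compatible} 1) Normal $p$-subgroups $V$ of $G$ and $V'$ of $G'$ \emph{correspond} if $I(V)$ and $I(V')$ do. Equivalently, $V\le\Ker\chi$ if and only if $V'\le\Ker\chi'$.

2) The bimodule $M$ is \emph{compatible} if the ideals $kI(R)$ of $kA$ and $kI(R')$ of $kA'$ correspond under $kM$.

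3) The bimodule $M$ is \emph{normalized} if, for some $\bar A'$-lattice $L'$ as in Lemma \ref{l:reduced} 3), the determinant of $M\otimes_{A'}L'$ has order prime to $p$.
\end{definition}

Since $M\otimes_{A'}L'$ has rank prime to $p$, we can normalize $M$ by twisting it with a linear character $G\to\Od^\times$ of $p$-power order. This does not change $kM$.

\begin{subsec} \label{s:weiss} We use \emph{Weiss' theorem} \cite{We} in the form of \cite[Theorem 1.2]{MSZ}. Let $Q_0$ be a normal subgroup of a $p$-group $Q$, and let $X$ be an $\Od Q$-lattice which is free over $Q_0$. If $X^{Q_0}$ is a permutation module for $Q/Q_0$, then $X$ is a permutation module. Here $X^{Q_0}$ is isomorphic to the module of $Q_0$-coinvariants of $X$.
\end{subsec}

\begin{subsec} \label{s:var} For a group $H$, let $\mathcal V_H$ be the maximal ideal spectrum of $H^{\mathrm{ev}}(H,k)$. We recall the following facts on the variety $\mathcal V_H(N)$ of a $kH$-module $N$ (see \cite[Chapter 5]{Be}).

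The variety is zero exactly when $N$ is projective. Restriction and induction of modules correspond to inverse and direct image under the finite map $\mathcal V_{H_0}\to\mathcal V_H$, for $H_0\le H$. The variety of $\Hom_k(N_1,N_2)$ is $\mathcal V_H(N_1)\cap\mathcal V_H(N_2)$. If $\mathcal V_H(N)$ is a union of two closed cones meeting only in $0$, then $N$ decomposes accordingly, by Carlson's connectedness theorem. Each subgroup of order $p$ defines a line in $\mathcal V_H$, and non-conjugate subgroups define different lines.

We also use the following standard fact. If $h\in H$ is $p$-singular and a lattice is projective over the subgroup of order $p$ of $\gen h$, then its character vanishes at $h$.
\end{subsec}

\begin{lemma} \label{l:lift} Let $X$ be an $\Od H$-lattice. A decomposition $kX=N_1\oplus N_2$ with $\mathcal V_H(N_1)\cap\mathcal V_H(N_2)=0$ lifts to a decomposition of $X$.
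\end{lemma}

\begin{proof} Let $e\in\End_\Od(X)$ be an idempotent which lifts the projection $\bar e$ on $N_1$ and is $H$-invariant modulo $\pi^n$. The residues of $({}^he-e)/\pi^n$ form a cocycle $\delta$ with $\delta=\bar e\delta+\delta\bar e$. So $\delta$ takes values in the projective module $\Hom_k(N_1,N_2)\oplus\Hom_k(N_2,N_1)$, and is the coboundary of an element $y$ of this module. Modulo $\pi^{n+1}$, the element $e-\pi^ny$ is an $H$-invariant idempotent. Continue and pass to the limit.
\end{proof}

\section{Elements of order $p$ and their partners}

\begin{subsec} \label{s:z} Let $z\in G$ have order $p$, and put $C=C_G(z)$ and $H=\gen z\times G'$. Let $j_1,\dots,j_l$ represent the conjugacy classes of primitive idempotents of $\Od Cb$. The functions
\[d_i:\Irr(A)\to\bar K,\qquad d_i(\chi)=\chi(zj_i),\]
are the columns of the generalized decomposition matrix which belong to $z$. They form a basis of the space $D(z)$ spanned by the functions $\chi\mapsto\chi(g)$ with $g_p=z$. If $y$ and $z$ are not conjugate, then $D(y)\cap D(z)=0$.

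The $\Od H$-lattice $\Res_HM$ is a direct sum of copies of the lattices $X_i:=j_iM$, each of which occurs. The trace of $(z,h)$ on $X_i$ is $\sum_\chi d_i(\chi)\chi'(h^{-1})$.

We have $\End_{\Od H}(M)=A^{\gen z}$. Since $M$ is projective over $G'$, the stable endomorphism algebra of $\Res_H kM$ is
\[(kA)^{\gen z}/\Tr_1^{\gen z}(kA)\simeq kCb.\]
If $z\in R$, then $\Tr_1^{\gen z}(kA)\subseteq kI(R)$ is nilpotent. In this case each $X_i$ is indecomposable and not projective.
\end{subsec}

\begin{proposition} \label{p:partner} There is an element $z'\in G'$ of order $p$, unique up to conjugacy, such that $\mathcal V_H(kM)$ is the line defined by $w:=(z,z')$. We call $z'$ the \emph{partner} of $z$. Moreover, $D(z)=D(z')$, and $z$ is the partner of $z'$ with respect to $M^*$.
\end{proposition}

\begin{proof} The cone $\mathcal V_H(kM)$ meets the hypersurface $\mathcal V_{G'}$ of $\mathcal V_H$ only in $0$, so it is a finite union of lines. The module decomposes accordingly, and there are no nonzero stable maps between summands belonging to different lines. By Lemma \ref{l:reduced} 2), the stable endomorphism algebra is nonzero and indecomposable. Hence there is exactly one line.

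Since $d_i\ne0$, there is $h\in G'$ such that $(z,h)$ has nonzero trace on $X_i$. For any such $h$, the lattice $M$ is not projective over the subgroup of order $p$ of $\gen{(z,h_p)}$. But $M$ is projective over $G$ and over $G'$, so $h_p$ has order exactly $p$, and our line is the one defined by $(z,h_p)$. This proves the existence and uniqueness of $z'$.

It also shows that $\sum_\chi d_i(\chi)\chi'(h^{-1})$ vanishes unless $h_p$ is conjugate to $z'$. By the orthogonality relations, $d_i\in D(z')$. So $D(z)\subseteq D(z')$, and by symmetry $D(z')\subseteq D(y)$, where $y$ is the partner of $z'$. Therefore $y$ is conjugate to $z$, and the spaces are equal.
\end{proof}

\begin{lemma} \label{l:where} Let $z'$ be the partner of $z$.

{\rm1)} If $z\in Z(P)$, then $z\in Z(R)$ and $z'\in Z(R')$.

{\rm2)} If $M$ is compatible and $z\in R$, then $z'\in R'$.
\end{lemma}

\begin{proof} 1) We have $z\in Z(R)$ because $C_G(R)\le RZ$. The class sum $s$ of $z$ maps to the unit $|G:C|$ of $\bar A$, so $sb\in Z(A)^\times$. Let $y\in Z(A')^\times$ correspond to $v^{-1}sb$. By (\ref{e:degrees}), the coefficient of $h\in G'$ in $y$ is
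\[\frac1{|G'|}\sum_\chi\omega_\chi(v^{-1}s)\chi'(1)\chi'(h^{-1})=\frac{\theta(z,h)}{|C|}.\]
As $y$ is a unit, $\Br_{R'}(y)\ne0$. So $\theta(z,h)\neq0$ for some $h\in C_{G'}(R')=Z(R')\times Z'$, and $z'$ is conjugate to $h_p\in Z(R')$.

2) The lattice $\bar M=M/MI(R')$ is projective over $G'/R'$, and its character is
\begin{equation} \label{e:average}
\bar\theta(g,hR')=|R'|^{-1}\sum_{r\in R'}\theta(g,hr).
\end{equation}
The trace of $z$ on $\bar M\otimes_{\bar A'}L'$ is nonzero, since the rank is prime to $p$. Hence $\bar\theta(z,hR')\neq0$ for some $h$, and by (\ref{e:average}) we may take $h_p=z'$. So $\bar M$ is not projective over $\gen{(z,z'R')}$. By compatibility, $z$ acts trivially on $k\bar M$, so $(z,z'R')$ acts on it as $(1,z'R')$. If $z'\notin R'$, this action would be free.
\end{proof}

\begin{subsec} \label{s:Y} Put $C'=C_{G'}(z')$, and define $j'_m$ and $d'_m$ as in \ref{s:z}. By Proposition \ref{p:partner} there are again $l$ of them. For a $p$-th root of unity $\zeta$, let $Y_m^\zeta$ be the right module $j'_mA'$, with $z$ acting by left multiplication with $\zeta z'$ (extend scalars if $\zeta\notin\Od$). As a module for $H$, it is induced from the module $j'_m\Od C'$ for
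\[H_0:=\gen z\times C'=\gen w\times C'=N_H(\gen w),\]
on which $w$ acts as the scalar $\zeta$. The trace of $(z,h)$ on $Y_m^\zeta$ is $\zeta\sum_\chi d'_m(\chi')\chi'(h^{-1})$. We write $Y_m=Y_m^1$. If $z'\in R'$, then $Y_m$ is indecomposable, as in \ref{s:z}.
\end{subsec}

\begin{lemma} \label{l:closure} Assume that $z\in R$, $z'\in R'$, and that each $X_i$ is isomorphic to some $Y_m$. Then the normal closures of $z$ in $G$ and of $z'$ in $G'$ correspond.
\end{lemma}

\begin{proof} The $l$ lattices $X_i$ have different characters, so every $Y_m$ occurs. Hence, for any $\bar KA'$-module $N'$, the element $z$ acts trivially on all $X_i\otimes_{A'}N'$ if and only if it acts trivially on all $Y_m\otimes_{A'}N'$. This says that $z\in\Ker\chi$ if and only if $z'\in\Ker\chi'$.
\end{proof}

\section{Lifting the normal subgroup correspondence}

In this section we assume that $M$ is compatible and normalized. The first step of the next proof adapts to lattices a theorem of D.J.~Benson \cite{Be2} on modules whose variety is a line.

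\begin{proposition} \label{p:key} Let $z\in Z(R)$ and $z'\in Z(R')$ be partners. Then their normal closures correspond.
\end{proposition}

\begin{proof} \emph{Step 1: $X_i$ is induced from $H_0$.} The variety $\mathcal V_H(kX_i)$ is the line of $w$. So $\mathcal V_{H_0}(kX_i)$ is a finite union of lines, including the line $\ell$ of $w$. By Lemma \ref{l:lift},
\[\Res_{H_0}X_i=U_i\oplus\tilde U_i,\]
where $kU_i$ has variety $\ell$ and the variety of $k\tilde U_i$ meets $\ell$ only in $0$. Thus $\tilde U_i$ is projective over $\gen w$, and $U_i$ is projective over every other subgroup of order $p$ of $H_0$.

Let $f:\Ind_{H_0}^HU_i\to X_i$ be the natural map. By the Mackey formula, $f$ is a stable isomorphism over $\gen w$. So the cone of $kf$ is projective over $\gen w$. Its variety lies in the line of $w$, so it is projective, and $kf$ is a stable isomorphism.

By compatibility, $z$ acts trivially on the $R'$-coinvariants of $kX_i$. As $R'\le C'$, the same holds for $kU_i$, and as $R'$ is normal in $H$, it holds for $\Ind_{H_0}^HkU_i$. A nonzero projective $kH$-module does not have this property. So neither the domain nor the codomain of $kf$ has a nonzero projective summand. Hence $kf$ and $f$ are isomorphisms.

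\emph{Step 2: $U_i$ is indecomposable over $C'$.} The lattice $U_i$ is projective over $C'$. Let $n_{im}$ be the multiplicity of $j'_m\Od C'$ in it, and let $\Phi_m$ be the character of $j'_m\Od C'$. By Step 1 and by symmetry, there are matrices $n$ and $n'$ of non-negative integers such that
\begin{equation} \label{e:mult}
X_i\simeq\bigoplus_mY_m^{\oplus n_{im}},\qquad Y_m\simeq\bigoplus_iX_i^{\oplus n'_{mi}}\qquad\text{as right $A'$-modules.}
\end{equation}

If $h\in C'$ is $p$-singular, then the subgroup of order $p$ of $\gen{w^rh}$ differs from $\gen w$ for all $r$, so the character of $U_i$ vanishes at $w^rh$. Therefore the $\zeta$-eigenspace of $w$ in $\bar K\otimes U_i$ affords a character of $C'$ which vanishes on the $p$-singular elements. This character is $\sum_mn_{im}(\zeta)\Phi_m$ for some integers $n_{im}(\zeta)$, and $\sum_\zeta n_{im}(\zeta)=n_{im}$. Inducing to $H$ and using \ref{s:Y}, we get
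\[d_i=\sum_ma_{im}d'_m,\qquad\text{where } a_{im}=\sum_\zeta\zeta\, n_{im}(\zeta).\]
By symmetry, $d'_m=\sum_ia'_{mi}d_i$, so $aa'=1$. The matrices $a$ and $a'$ are congruent to $n$ and $n'$ modulo the prime above $p$, whence $nn'\equiv1\pmod p$.

It follows that $nn'-1$ has non-negative entries. By (\ref{e:mult}), it annihilates the positive vector formed by the ranks of the $X_i$. So $nn'=1$, and $n$ is a permutation matrix. We renumber so that $n=n'=1$.

\emph{Step 3: $w$ acts trivially on $U_i$.} Let $(c_{im})$ and $(c'_{im})$ be the Cartan matrices of $\Od Cb$ and $\Od C'b'$. By Step 1, there are isomorphisms
\[j_iAj_m\simeq\Hom_{\Od G'}(X_m,X_i)\simeq\Hom_{\Od C'}(U_m,U_i)\oplus\Hom_{\Od C'}(U_m,\tilde U_i)\]
of modules for $\gen z\simeq H_0/C'$. The left side is the direct sum of a free module and a trivial module of rank $c_{im}$. The last summand on the right is free, because $\Hom_\Od(U_m,\tilde U_i)$ is projective over $H_0$. So $\Hom_{\Od C'}(U_m,U_i)$, which has rank $c'_{im}$ by Step 2, has a trivial direct summand of rank $c_{im}$. Thus $c_{im}\le c'_{im}$, and by symmetry equality holds.

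Consequently $w$ commutes with all $C'$-endomorphisms of the progenerator $\bigoplus_iU_i$, so it acts as a central element of $\Od C'b'$. Partition the irreducible constituents of the $\Phi_m$ into sets $\mathcal A_\zeta$ according to the eigenvalue $\zeta$ of this element. By Step 2, the part of each $\Phi_m$ which belongs to $\mathcal A_\zeta$ vanishes on the $p$-singular elements. Hence
\[\sum_{\psi\in\mathcal A_\zeta}\psi(x)\psi(y)=0\qquad\text{for all $p$-regular $x\in C'$ and $p$-singular $y\in C'$.}\]
By Osima's converse of block orthogonality \cite{Os}, a set of characters with this property is a union of blocks. So by Lemma \ref{l:reduced} 2), $w$ acts on all the $U_i$ as one scalar $\zeta$, and $X_i\simeq Y_i^\zeta$.

Now $z'$ acts trivially on $L'$, so $z$ acts on $M\otimes_{A'}L'$ as the scalar $\zeta$. Since $M$ is normalized, $\zeta=1$, and Lemma \ref{l:closure} applies.
\end{proof}

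\begin{corollary} \label{c:R} The subgroups $R$ and $R'$ correspond.
\end{corollary}

\begin{proof} We use induction on $|G|$. If $R$ and $R'$ are elementary abelian, then by Lemma \ref{l:where} 2), Proposition \ref{p:key} applies to each of their nontrivial elements, and the statement follows.

Otherwise, choose an element of order $p$ in $\Phi(R)\cap Z(P)$ or in $\Phi(R')\cap Z(P')$. By Lemma \ref{l:where} 1) and Proposition \ref{p:key}, there are nontrivial corresponding normal subgroups $V\le R$ and $V'\le R'$ with $V\le\Phi(R)$ or $V'\le\Phi(R')$. Now $V\le\Phi(R)$ if and only if $kI(V)\subseteq (kI(R))^2$, and similarly for $V'$. By compatibility, both inclusions hold. So $(G/V,b)$ and $(G'/V',b')$ are reduced, and we may apply the induction hypothesis to the compatible and normalized bimodule $M/I(V)M$.
\end{proof}

\section{Compatible equivalences are graded and basic}

We keep the assumption that $M$ is compatible and normalized. The plan of this section is that of the proof of the $F^*$-theorem, and the use of involutions for $p=2$ is due to M.~Hertweck \cite{He}. We give complete proofs, because we need twisted group algebras of two different groups.

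\begin{subsec} \label{s:identify} By Corollary \ref{c:R}, the group $R$ acts trivially on $M/MI(R')$. By Weiss' theorem, $M$ has a basis permuted by $R\times P'$. Both $R$ and $P'$ act freely on this basis, and $R$ stabilizes each $R'$-orbit. So each point stabilizer is the graph of an injective homomorphism $\varphi:R\to R'$, which is bijective by symmetry.

Since $A^R$ is local, $M$ is indecomposable over $R\times G'$. Hence it is a direct summand of the $(\Od R,A')$-bimodule ${}_\varphi A'$ for one such $\varphi$. This bimodule is indecomposable too, so $M\simeq{}_\varphi A'$. The left action of $A$ now gives an algebra isomorphism $A\to A'$ extending $\varphi$. We use it to identify
\[A=A'=M,\qquad R=R'.\]

As an $(\Od R,\Od R)$-bimodule, $A$ is the direct sum of the indecomposable bimodules $\Od Rgb$, for $g\in[G/RZ]$. The isomorphism class of $\Od Rgb$ determines the image of $g$ in $\Out(R)$. By the Krull--Schmidt theorem, $G$ and $G'$ induce the same automorphisms of $R$. So we may identify $G/RZ$ and $G'/R'Z'$ with one subgroup $\bar\Gamma$ of $\Out(R)$, and assume that $P$ and $P'$ have the same image $S$ in $\bar\Gamma$. The isomorphisms $P/R\simeq S\simeq P'/R$ give two homomorphisms
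\[\rho,\rho':S\to\bar A^\times,\]
and $c(x):=\rho(x)\rho'(x)^{-1}$ lies in the image of $A^R$ for all $x\in S$.
\end{subsec}

\begin{lemma} \label{l:cocycle} The homomorphisms $\rho$ and $\rho'$ are conjugate in $\bar A^\times$.
\end{lemma}

\begin{proof} Let $S$ act on $\bar A$ by conjugation through $\rho'$. We must show that the cocycle $c$ is a coboundary. As $Z'$ is a $p'$-group, $\bar A$ has an $S$-stable basis which contains $1$ and consists of images of elements of $G'$, one for each element of $\bar\Gamma$.

Let $r$ be the rank of $L'$. Since $M$ is normalized, $c(x)$ has determinant $1$ on $L'$. By Lemma \ref{l:reduced} 1), $c(x)$ is congruent modulo $p$ to a scalar $a$, and then $a^r\equiv1\equiv a^{|S|}\pmod p$. So $c(x)=1+py(x)$ with $y(x)\in\bar A$.

If $p=2$, the residue of $y(x)$ lies in $kT'$, the span of the basis elements of order at most $2$ in $\bar\Gamma$. The only idempotents in $kT'$ are $0$ and $1$. Indeed, if $s$, $t$ and $st$ are involutions in $\bar\Gamma$, then the basis elements belonging to $s$ and $t$ are distinct and commute. So no involution occurs in the support of the square of an element of $kT'$.

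We will replace $c(x)$ by $u^{-1}c(x)\,{}^xu$, for various $u\in1+p\bar A$. This changes neither the determinant of $c(x)$ nor the residues of the coefficients of $y(x)$ at the basis elements fixed by $x$. Let $S_0\le S_1\le S$ with $|S_1:S_0|=p$, and assume that $c$ is trivial on $S_0$. It suffices to make $c$ trivial on $S_1$.

Let $x\in S_1\setminus S_0$. Then $c(x)$ depends only on $xS_0$, and lies in $\Lambda=\bar A^{S_0}$. The $S_0$-orbit sums form a basis of $\Lambda$ permuted by $S_1/S_0$. For $y\in\Lambda$, let $y_0$ be the part of $y$ supported on the fixed orbit sums. Suppose that $c(x)=1+\pi^ny$, with $y\in\Lambda$ and $\pi^n\in p\Od$. By completeness, it is enough to achieve $y\in\pi\Lambda$ by a replacement with $u\in1+\pi^n\Lambda$.

Expanding $c(x)\cdot{}^xc(x)\cdots{}^{x^{p-1}}c(x)=c(x^p)=1$, we get
\[\Tr_{S_0}^{S_1}(y)+\pi^n\sum_{0\le i<j<p}{}^{x^i}y\cdot{}^{x^j}y\equiv0\pmod{\pi^{n+1}}.\]
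In particular the trace of $y$ vanishes modulo $\pi$, so $y-y_0\in(x-1)\Lambda+\pi\Lambda$. After a replacement, $y\equiv y_0\pmod\pi$. Taking fixed parts in the congruence gives
\[py_0+\pi^n\tbinom p2(y_0^2)_0\equiv0\pmod{\pi^{n+1}}.\]
If $p$ is odd, or if $p=2$ and $\pi^n\in2\pi\Od$, then $y_0\in\pi\Lambda$, as required.

In the remaining case $p=2$, and we write $c(x)=1+2y$, still with $y\equiv y_0\pmod\pi$. For every $x\in S_1\setminus S_0$ we have $y+{}^xy+2y\cdot{}^xy=0$. Comparing coefficients at the basis elements of $\bar A$ fixed by $x$, we see that $\Br_{\gen x}(\bar y)$ is an idempotent, where $\bar y$ is the residue of $y$. This idempotent lies in $kT'$. So it is a scalar $\varepsilon\in\{0,1\}$, namely the coefficient of $1$ in $\bar y$. Each element of an $S_1$-stable $S_0$-orbit is fixed by some $x\in S_1\setminus S_0$, so $y_0\equiv\varepsilon\pmod\pi$.

If $\varepsilon=1$, then $-c(x)\in1+2\pi\Lambda$. By the case already treated, $-c(x)=u\cdot{}^xu^{-1}$ for some unit $u$, so $-c(x)$ has determinant $1$ on $L'$. This is impossible, as $r$ is odd. Hence $\varepsilon=0$ and $y\in\pi\Lambda$.
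\end{proof}

\begin{theorem} \label{t:compatible} Let $(G,b)$ and $(G',b')$ be reduced pairs, and let $M$ be a compatible Morita bimodule. Then there is an isomorphism $G/Z\simeq G'/Z'$, whose graph has inverse image $\ddot G$ in $G\times G'$, and a linear character $\lambda:\ddot G\to\Od^\times$ such that
\[M\simeq\Ind_{\ddot G}^{G\times G'}(\lambda).\]
Thus $M$ induces a basic $\Gamma$-graded Morita equivalence in the sense of \cite[Definition 4.2]{CM}, and it is given by the graded algebra isomorphism
\[A\to A',\qquad gb\mapsto\lambda(g,g')g'b'\quad\text{for }(g,g')\in\ddot G.\]
\end{theorem}

\begin{proof} Twisting by a linear character of $G$ does not affect the conclusion, so we may assume that $M$ is normalized, and use the identifications of \ref{s:identify}. By Lemma \ref{l:cocycle}, $M/MI(R)=\bar A$ is a permutation module for $P\times P'$. By Weiss' theorem, $M$ is a $p$-permutation $\Od(G\times G')$-module.

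The group $\mathcal N=N_{G\times G'}(\Delta R)$ consists of the pairs $(g,g')$ which induce the same automorphism of $R$. It projects onto $G$ and onto $G'$, with kernels $1\times Z(R)Z'$ and $Z(R)Z\times1$. It acts on the Brauer quotient $F:=M(\Delta R)=kZ(R)$ by
\[(g,g')\cdot y={}^gy\,\Br_R(gg'^{-1}).\]
For $n=(g,g')$, write $\Br_R(gg'^{-1})=\lambda(n)u(n)$, where $\lambda(n)\in k^\times$ and $u(n)\in U:=1+J(kZ(R))$. Then $\lambda$ is a homomorphism and $u$ is a cocycle.

A Sylow $p$-subgroup $\Sigma$ of $\mathcal N$ permutes a basis of $F$. Its subgroup $1\times Z(R)$ permutes this basis regularly, so up to a scalar the basis is a coset of $Z(R)$ in $U$. Hence the class of $u$ in $H^1(\mathcal N,U/Z(R))$ vanishes on $\Sigma$. As $U$ is abelian of $p$-power exponent, the class is zero.

So there is $y\in U$ such that $\mathcal N$ permutes the lines $kyt$, for $t\in Z(R)$. Let $\ddot G$ be the stabilizer of $ky$. Then $F\simeq\Ind_{\ddot G}^{\mathcal N}(\lambda)$, and $\ddot G$ contains $\Delta R$ and $Z\times Z'$. Both $1\times Z(R)$ and $Z(R)\times1$ permute the lines regularly. Therefore $\ddot G$ projects onto $G$ and $G'$ with kernels $1\times Z'$ and $Z\times1$, and it defines an isomorphism $G/Z\simeq G'/Z'$.

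Lift $\lambda$ to a character of $\ddot G$ of order prime to $p$, and put $M_1=\Ind_{\ddot G}^{G\times G'}(\lambda)$. Then $F$ is a direct summand of the $k\mathcal N$-module $M_1(\Delta R)$. Choose a vertex $Q$ of $M$ containing $\Delta R$. Since $Q\cap(G\times1)=1$, we have $Q\cap(R\times R)=\Delta R$, so $N_{G\times G'}(Q)\le\mathcal N$. Thus $M(Q)=F(Q)$ is a direct summand of $M_1(Q)$ as a module for $N_{G\times G'}(Q)$. By Brou\'e's correspondence \cite[Theorem 3.2]{Br}, $M$ is a direct summand of $M_1$. Both have rank $|G':Z'|$, so $M\simeq M_1$.
\end{proof}

\section{Ext algebras and abelian normal subgroups}

\begin{subsec} \label{s:PI} We need two more known results. The first is due to J.F.~Carlson \cite{Ca}. If $N$ is a $kH$-module and $x\in\Ext^i_{kH}(N,N)$ is not nilpotent, then there are an elementary abelian $p$-subgroup $E$ of $H$ and a cyclic shifted subgroup $\gen u$ of $kE$ such that the restriction of $x$ to $\gen u$ is not nilpotent. We use it for $i>0$.

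The second is the Amitsur--Levitzki theorem. For $n\ge2$, the standard polynomial $s_{2n-2}$ vanishes on $M_r(k)$ when $r<n$, but not on $M_n(k)$. So the multilinear polynomial
\[f_n=x_0\,s_{2n-2}(x_1,\dots,x_{2n-2})\]
vanishes on $M_r(k)$ for $r<n$, and takes a value of nonzero trace on $M_n(k)$.
\end{subsec}

\begin{proposition} \label{p:abelian} If $R$ and $R'$ are abelian, then $M$ is compatible.
\end{proposition}

\begin{proof} As $|G|_p=|G'|_p$, we may assume that $R$ and $R'$ are nontrivial. Let $N$ be a $k\bar A$-module of dimension $n\ge2$, let $N'=M^*\otimes_AN$, and put
\[\mathcal E=\Ext^{\mathrm{ev}}_{kG}(N,N)\simeq\Ext^{\mathrm{ev}}_{kG'}(N',N').\]

The kernel of the action of $G/RZ$ on $\Omega_1(R)$ is a normal $p$-subgroup, so it is trivial. Hence $G/RZ$ acts faithfully on the irreducible variety $\mathcal V_R$. Choose a nonzero point $\epsilon:H^{\mathrm{ev}}(R,k)\to k$ with trivial stabilizer. Restriction to $RZ$, followed by $\epsilon\otimes1$, is an algebra homomorphism
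\[\tau:\mathcal E\to H^{\mathrm{ev}}(R,k)\otimes\End_k(N)\to\End_k(N).\]
By the Chinese remainder theorem, there is $\eta\in H^{\mathrm{ev}}(R,k)$ without constant term such that $\epsilon(\eta)=1$ and $\epsilon({}^g\eta)=0$ for all $g\notin RZ$. For $a\in\End_k(N)$, the Mackey formula gives
\[\tau(\operatorname{cores}_{RZ}^G(\eta\otimes a))=a.\]
So the images of the homogeneous elements of positive degree span $\End_k(N)$. By multilinearity, there are such elements $x_i$ for which $x=f_n(x_0,\dots,x_{2n-2})$ has an image of nonzero trace. Thus $x$ is homogeneous of positive degree and not nilpotent.

By \ref{s:PI}, the restriction of $x$ to a cyclic shifted subgroup $\gen u$ of some elementary abelian subgroup $E$ of $G'$ is not nilpotent. Restriction and periodicity give an algebra homomorphism
\[\tau':\mathcal E\to\underline{\End}_{k\gen u}(N')\]
to the stable endomorphism algebra, and $\tau'(x)$ is not nilpotent. The semisimple quotient of that algebra is $\prod_{i<p}M_{m_i}(k)$, where $m_i$ is the number of Jordan blocks of size $i$ of $u$ on $N'$. As $\tau'(x)$ is a value of $f_n$, some $m_i$ is at least $n$. In particular, $\dim N'\ge\dim N$.

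Apply this to the direct sum of two copies of a simple module, and use symmetry. We find that corresponding simple modules, and hence all corresponding modules, have the same dimension.

Now take $N=k\bar A\oplus k\bar A$. Since $\dim N'=n$, we must have $m_1=n$, so $u$ acts trivially on $N'$. The image of $\tau'$ in $\End_k(N')$ acts irreducibly, for otherwise all values of $f_n$ on it would be nilpotent. Each element of $C_{G'}(E)$ defines an automorphism of the restriction functor to $\gen u$, so it commutes with this image. Hence $C_{G'}(E)$ acts on $N'$ by scalars, and its $p$-elements act trivially.

Every simple $kA'$-module is a composition factor of $N'$. The elements of $G'$ which act trivially on all these simple modules form a normal subgroup whose image in $G'/Z'$ is a $p$-group. So $E\le R'$. As $R'$ is abelian, $R'\le C_{G'}(E)$, and $R'$ acts trivially on $N'$. This means that $kI(R')$ is contained in the ideal which corresponds to $kI(R)$. By symmetry, the two ideals are equal.
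\end{proof}

\section{Blocks of $p$-solvable groups}

A character is \emph{$p$-rational} if its values lie in a cyclotomic field of conductor prime to $p$, or equivalently, in $W$. I.M.~Isaacs \cite{Is} proved, for every prime $p$, that each irreducible Brauer character of a $p$-solvable group lifts to a $p$-rational irreducible character.

\begin{lemma} \label{l:rational} Let $(G,b)$ and $(G',b')$ be reduced pairs.

{\rm1)} If $\chi\in\Irr(A)$ is $p$-rational with irreducible reduction, then $\Phi(R)\le\Ker\chi$. If $p$ is odd, then $R\le\Ker\chi$.

{\rm2)} If $M$ is normalized, then $\chi$ is $p$-rational if and only if $\chi'$ is.
\end{lemma}

\begin{proof} 1) The character $\chi$ occurs exactly once in a projective $WG$-module, so it is afforded by a $WG$-lattice. The group $R$ acts trivially on its simple reduction. A finite subgroup of the kernel of $\mathrm{GL}_n(W)\to\mathrm{GL}_n(k)$ is trivial if $p$ is odd, and elementary abelian if $p=2$.

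2) We may enlarge $\Od$ so that $K$ contains all character values and is Galois over the field of fractions of $W$. An element $\sigma$ of the Galois group acts trivially on $k$. So the $(A,A)$-bimodule $M^\sigma\otimes_{A'}M^*$ reduces to $kA$, and in particular it is compatible. By Theorem \ref{t:compatible}, it is the twist of a $p$-permutation module by a linear character $\mu$ of $G$ of $p$-power order. The only $p$-permutation lift of $kA$ is $A$, so $M^\sigma\simeq\mu\otimes M$.

Since $L'$ is defined over $W$ and $M$ is normalized, $M^\sigma\otimes_{A'}L'$ and $M\otimes_{A'}L'$ have the same determinant. Their rank is prime to $p$, so $\mu=1$. Hence $M^\sigma\simeq M$, and the bijection $\chi\mapsto\chi'$ commutes with $\sigma$.
\end{proof}

\begin{theorem} \label{t:reduced} Let $(G,b)$ and $(G',b')$ be reduced pairs with $G$ and $G'$ $p$-solvable. Then every bimodule $M$ inducing a Morita equivalence between $\Od Gb$ and $\Od G'b'$ has the form $\Ind_{\ddot G}^{G\times G'}(\lambda)$ of Theorem \ref{t:compatible}. In particular, $G/Z\simeq G'/Z'$, and the equivalence is graded, basic, and induced by a graded algebra isomorphism.
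\end{theorem}

\begin{proof} By Theorem \ref{t:compatible}, we need only show that $M$ is compatible. We may normalize $M$, and then the bijection $\chi\mapsto\chi'$ and its inverse preserve $p$-rationality, by Lemma \ref{l:rational} 2). We prove by induction on $|G|_p=|G'|_p$ that every $M$ with this last property is compatible.

If $R$ and $R'$ are elementary abelian, this is Proposition \ref{p:abelian}. So by symmetry we may assume that $\Phi(R)\ne1$. Choose $z\in\Phi(R)\cap Z(P)$ of order $p$. Its partner $z'$ lies in $R'$, by Lemma \ref{l:where} 1).

We first show that $z$ acts trivially on $\bar M=M/MI(R')$. For $\chi'\in\Irr(\bar A')$ and $g\in G$ we have
\[\chi(g)=\frac1{|G':R'|}\sum_{\bar h\in G'/R'}\bar\theta(g,\bar h)\chi'(\bar h).\]
By (\ref{e:average}) and the proof of Proposition \ref{p:partner}, $\bar\theta(z,\bar h)=0$ when $\bar h$ is $p$-singular. The same holds for $\bar\theta(1,\bar h)$, by projectivity. So $\chi(1)-\chi(z)$ is a linear function of the Brauer character of $\chi'$. By Isaacs' theorem, each irreducible Brauer character of $\bar A'$ has a $p$-rational lift $\chi'\in\Irr(\bar A')$. The corresponding $\chi$ is $p$-rational with irreducible reduction, so $\chi(z)=\chi(1)$ by Lemma \ref{l:rational} 1). Hence the linear function is zero, and $z$ acts trivially on $\bar M$.

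By Weiss' theorem, applied to the normal subgroup $R'$ of $\gen z\times P'$, the module $\Res_HM$ is a $p$-permutation module. Each $X_i$ is indecomposable and not projective, and its vertices meet $G'$ trivially. By Proposition \ref{p:partner}, $\gen w$ is one of them. So $X_i$ is a direct summand of $\Ind_{\gen w}^H(\Od)b'$, which is a direct sum of copies of the indecomposable lattices $Y_m$. By Lemma \ref{l:closure}, the normal closures $V$ of $z$ and $V'$ of $z'$ correspond.

Since $V\le\Phi(R)$, the pair $(G/V,b)$ is reduced. We check that $(G'/V',b')$ is reduced too. We have $kI(V)\subseteq J(kA)^2$, so $kI(V')\subseteq J(kA')^2$. Write $O_{p'}(G'/V')=V'F/V'$ with $F$ a $p'$-group. By the Frattini argument, $G'=V'N_{G'}(F)$, so
\[kN_{G'}(F)b'+J(kA')^2=kA'.\]
A subalgebra which supplements the square of the radical is the whole algebra. Since $Z'\le N_{G'}(F)$, comparing dimensions gives $N_{G'}(F)=G'$, whence $F=Z'$. So $O_{p'}(G'/V')$ is central, and the pair is reduced by the Hall--Higman lemma.

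The bimodule $M/I(V)M$ inherits the rationality property, so it is compatible by induction. Therefore $M$ is compatible.
\end{proof}

\begin{subsec} \label{s:fong} By work of Fong, Dade and Puig (see \cite[Section 10.6]{Li}), every block of a $p$-solvable group is basic Morita equivalent to some $\Od_\alpha\Gamma$, where $\Gamma$ is $p$-solvable, $O_{p'}(\Gamma)=1$ and $\alpha\in H^2(\Gamma,k^\times)$. Realizing $\alpha$ by a central $p'$-extension, we see that these algebras are exactly the algebras $\Od Gb$ of the reduced pairs with $G$ $p$-solvable.

A Morita equivalence is basic if and only if the vertices of its bimodule meet both direct factors trivially \cite[Corollary 7.4]{Pu}. So, by the Mackey formula, inverses and composites of basic equivalences are basic. Basic equivalences preserve defect groups and fusion systems \cite[Theorem 9.11.2]{Li}.
\end{subsec}

\begin{theorem} \label{t:basic} Let $B$ and $B'$ be block algebras over $\Od$ of $p$-solvable groups, or more generally, blocks each of which is basic Morita equivalent to a block of a $p$-solvable group. Then every Morita equivalence between $B$ and $B'$ is basic. In particular, if $B$ and $B'$ are Morita equivalent, then they have isomorphic defect groups and isomorphic fusion systems.
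\end{theorem}

\begin{proof} Compose the given equivalence on both sides with the basic equivalences of \ref{s:fong}, and apply Theorem \ref{t:reduced}.
\end{proof}

\begin{corollary} \label{c:class} {\rm1)} The assignment $(\Gamma,\alpha)\mapsto\Od_\alpha\Gamma$ is a bijection from the isomorphism classes of pairs as in \ref{s:fong} to the Morita equivalence classes of blocks of $p$-solvable groups over $\Od$.

{\rm2)} The principal blocks over $\Od$ of two $p$-solvable groups $G$ and $G'$ are Morita equivalent if and only if $G/O_{p'}(G)\simeq G'/O_{p'}(G')$. This holds in particular if $\mathbb Z_pG\simeq\mathbb Z_pG'$.
\end{corollary}

\begin{proof} 1) A graded isomorphism of twisted group algebras matches their cohomology classes. So the statement follows from \ref{s:fong} and Theorem \ref{t:reduced}.

2) The principal block of $\Od G$ is isomorphic to $\Od(G/O_{p'}(G))$. An isomorphism of group rings can be modified so that it preserves the augmentations, and then it matches the principal blocks.
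\end{proof}

\begin{corollary} \label{c:onesided} Let $p$ be odd, let $G$ be $p$-solvable with $O_{p'}(G)=1$, and let $G'$ be any finite group. If $\Od G$ and $\Od G'$ are Morita equivalent, then $G\simeq G'$.
\end{corollary}

\begin{proof} By a theorem of M.E.~Harris \cite{Ha}, for odd $p$ a group $H$ with only one $p$-block satisfies $C_H(O_p(H))\le O_p(H)$. So $(G',1)$ is reduced. The proof of Theorem \ref{t:reduced} uses the $p$-solvability of $G'$ in two places.

The first is the existence of $p$-rational lifts with $R'$ in their kernel. Here they are obtained from those of $G$, by Lemma \ref{l:rational}. The second is to show that $(G'/V',1)$ is reduced when $V\le\Phi(R)$. Here $\Od(G'/V')$ is Morita equivalent to the block algebra $\Od(G/V)$, so Harris' theorem applies again.
\end{proof}

\begin{remark} 1) If $G$ and $G'$ are $p$-groups, Theorem \ref{t:reduced} is the theorem of Roggenkamp, Scott and Weiss \cite{RS}, \cite{We}. For $G=G'$ and $Z=1$, it shows that the $F^*$-theorem holds over $\Od$ for $p$-solvable groups without any hypothesis on ideals other than the augmentation ideal.

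2) Theorem \ref{t:basic} applies to nilpotent and to inertial blocks. For $B=B'$, it says that every element of the Picard group of $B$ has endopermutation source. A block with a normal defect group has a source algebra of the form $\Od_\alpha\Gamma$, so by Theorem \ref{t:reduced} all its self-equivalences have linear source. This recovers the main theorems of \cite{LM} and removes their restriction for $p=2$.

3) By Proposition \ref{p:abelian} and Theorem \ref{t:compatible}, the conclusion of Theorem \ref{t:reduced} also holds for all reduced pairs with $R$ and $R'$ abelian, whether or not the groups are $p$-solvable. We have not proved it for arbitrary reduced pairs.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Be} D.J.~Benson, \emph{Representations and Cohomology II}, Cambridge University Press, 1991.

\bibitem{Be2} D.J.~Benson, Cohomology of modules in the principal block of a finite group, \emph{New York J. Math.} 1 (1995), 196--205.

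\bibitem{BKL} R.~Boltje, R.~Kessar and M.~Linckelmann, On Picard groups of blocks of finite groups, \emph{J. Algebra} 558 (2020), 70--101.

\bibitem{Br} M.~Brou\'e, On Scott modules and $p$-permutation modules: an approach through the Brauer morphism, \emph{Proc. Amer. Math. Soc.} 93 (1985), 401--408.

\bibitem{Ca} J.F.~Carlson, The cohomology ring of a module, \emph{J. Pure Appl. Algebra} 36 (1985), 105--121.

\bibitem{CM} T.~Cocone\c t and A.~Marcus, Group graded basic Morita equivalences, arXiv preprint, July 2016.

\bibitem{GMR} D.~Garc\'ia-Lucas, L.~Margolis and \'A.~del R\'io, Non-isomorphic $2$-groups with isomorphic modular group algebras, \emph{J. Reine Angew. Math.} 783 (2022), 269--274.

\bibitem{Ha} M.E.~Harris, On the $p$-deficiency class of a finite group, \emph{J. Algebra} 94 (1985), 411--424.

\bibitem{He} M.~Hertweck, Units of $p$-power order in principal $p$-blocks of $p$-constrained groups, arXiv:math/0612434.

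\bibitem{HK} M.~Hertweck and W.~Kimmerle, On principal blocks of $p$-constrained groups, \emph{Proc. London Math. Soc.} 84 (2002), 179--193.

\bibitem{Is} I.M.~Isaacs, Lifting Brauer characters of $p$-solvable groups, \emph{Pacific J. Math.} 53 (1974), 171--188.

\bibitem{Li} M.~Linckelmann, \emph{The Block Theory of Finite Group Algebras I, II}, Cambridge University Press, 2018.

\bibitem{LM} M.~Livesey and C.~Marchi, Picard groups for blocks with normal defect groups and linear source bimodules, arXiv:2008.05857.

\bibitem{MSZ} J.~MacQuarrie, P.~Symonds and P.~Zalesskii, Infinitely generated pseudocompact modules for finite groups and Weiss' Theorem, \emph{Adv. Math.} 361 (2020), 106925.

\bibitem{Os} M.~Osima, Notes on blocks of group characters, \emph{Math. J. Okayama Univ.} 4 (1955), 175--188.

\bibitem{Pu} L.~Puig, \emph{On the Local Structure of Morita and Rickard Equivalences between Brauer Blocks}, Progress in Math. 178, Birkh\"auser, 1999.

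\bibitem{RS} K.W.~Roggenkamp and L.L.~Scott, Isomorphisms of $p$-adic group rings, \emph{Ann. of Math.} 126 (1987), 593--647.

\bibitem{Sc} L.L.~Scott, Defect groups and the isomorphism problem, \emph{Ast\'erisque} 181--182 (1990), 257--262.

\bibitem{We} A.~Weiss, Rigidity of $p$-adic $p$-torsion, \emph{Ann. of Math.} 127 (1988), 317--332.

\bibitem{ZZ} K.~Zhang and Y.~Zhou, Blocks with one simple module and solvable groups, arXiv:2611.29140.

\end{thebibliography}

\end{document}
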